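\documentclass[final]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{defi}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\BS}{\mathrm{BS}}
\newcommand{\HT}{\mathrm{HT}}
\newcommand{\Sol}{\mathrm{Sol}}
\DeclareMathOperator{\diam}{diam}

\title{Regular maps and horocyclic products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which treebolic spaces and Sol geometries can be mapped into one another by a regular map, that is, by a large scale Lipschitz map of bounded multiplicity.

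In particular, there is a regular map from the Baumslag--Solitar group $\BS(1,m)$ to $\BS(1,n)$ if and only if $m$ and $n$ have a common power, and there is one between two Sol groups if and only if they are isomorphic. This extends the quasi-isometric classifications of Farb--Mosher and Eskin--Fisher--Whyte to maps that may fold and need not have dense image.

More generally, we consider the horocyclic product of the hyperbolic plane with the hyperbolic cone over an Ahlfors regular space. We prove that there is a regular map between two such products if and only if there is a David--Semmes regular map between the underlying spaces.
\end{abstract}
\maketitle

\section{Introduction}

A map between graphs of bounded degree is called \emph{regular} if it is Lipschitz and its fibres have bounded size. Subgroup inclusions, quasi-isometric embeddings and coarse embeddings of finitely generated groups are all regular. I.~Benjamini, O.~Schramm and \'A.~Tim\'ar \cite{BST} initiated the study of when one graph admits a regular map into another. The usual obstructions are growth, asymptotic dimension, the separation profile and the Poincar\'e profiles. None of these distinguishes between the Baumslag--Solitar groups
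\begin{equation*}
\BS(p,q)=\langle a,b \mid ba^pb^{-1}=a^q\rangle, \qquad 1\le |p|<|q|.
\end{equation*}
Indeed, they all have exponential growth and asymptotic dimension $2$, and D.~Hume, J.~M.~Mackay and R.~Tessera \cite{HMT} showed that all their profiles are $r/\log r$. This leaves the following cases of the problem, which to our knowledge were open.

\begin{question}\label{q:main}
(a) Which of these groups admit regular maps into one another? For instance, is there an injective Lipschitz map from $\BS(1,2)$ to $\BS(1,3)$?

(b) More generally, which treebolic spaces and Sol geometries admit regular maps into one another?
\end{question}

We answer both parts completely.

\subsection{Baumslag--Solitar groups, treebolic spaces and Sol}

For an integer $n\ge 2$ and $\al>0$, the \emph{treebolic space} $\HT_{n,\al}$ is the horocyclic product of the hyperbolic plane and the $(n+1)$-regular tree with edge length $(\log n)/\al$, see \cite{Wo}. The group $\BS(1,n)$ is quasi-isometric to $\HT_{n,1}$. For $\al\ge 1$ let $\Sol_\al$ be the Lie group $\R^2\rtimes\R$ with the left invariant metric $e^{-2t}dx^2+e^{2\al t}dy^2+dt^2$. Nothing is lost by assuming $\al\geq 1$, as $\al$ and $1/\al$ give isomorphic groups. Thurston's geometry Sol is $\Sol_1$.

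We say that $m$ and $n$ have a \emph{common power} if $m^i=n^j$ for some positive integers $i,j$. The quasi-isometric classification of the above spaces rests on two well-known theorems, see \cite{FM} and \cite{EFW1,EFW2}.

\begin{theorem}[Farb--Mosher, 1998]
For $m,n\ge2$ the groups $\BS(1,m)$ and $\BS(1,n)$ are quasi-isometric if and only if $m$ and $n$ have a common power.
\end{theorem}

\begin{theorem}[Eskin--Fisher--Whyte, 2012--2013]
For $\al,\be\ge 1$ the spaces $\Sol_\al$ and $\Sol_\be$ are quasi-isometric if and only if $\al=\be$.
\end{theorem}

P.~S.~Nairne \cite{N} extended the first theorem to all treebolic spaces, confirming a conjecture of Woess, and he also determined when one treebolic space embeds quasi-isometrically into another. The method of \cite{FM,N} is coarse separation, which is not available for maps that fold. Our first main result is the classification for regular maps.

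\begin{theorem}\label{t:class}
Let $m,n\ge 2$ and $\al,\be>0$, where the parameter of a Sol geometry is always at least $1$.
\begin{enumerate}
\item\label{i:TT} There is a regular map $\HT_{m,\al}\to\HT_{n,\be}$ if and only if either $\al<\be$, or $\al=\be$ and $m$, $n$ have a common power.
\item\label{i:TS} There is a regular map $\HT_{m,\al}\to\Sol_\be$ if and only if $\al\le\be$.
\item\label{i:SS} There is a regular map $\Sol_\al\to\Sol_\be$ if and only if $\al=\be$.
\item\label{i:ST} There is no regular map $\Sol_\al\to\HT_{n,\be}$.
\end{enumerate}
In the case $\al=\be$ of \eqref{i:TS} there is no coarse embedding. In every other case in which a regular map exists, there is even a quasi-isometric embedding.
\end{theorem}

Thus every $\BS(1,n)$ with $n\ge2$ maps regularly into the lattices of $\Sol_1$ without embedding coarsely into them. So the existence of a regular map is a strictly weaker relation than coarse embeddability, even for finitely presented groups.

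Together with a theorem of K.~Whyte \cite{Wh}, Theorem~\ref{t:class} answers Question~\ref{q:main}~(a).

\begin{cor}\label{c:BS}
Let $1\le|p|<|q|$ and $1\le |p'|<|q'|$. There is a regular map from $\BS(p,q)$ to $\BS(p',q')$ if and only if either $|p'|\ge 2$, or $|p|=|p'|=1$ and $|q|$, $|q'|$ have a common power.
\end{cor}

As translation-like actions yield regular maps \cite{J}, it follows for example that $\BS(1,2)$ has no translation-like action on $\BS(1,3)$.

\subsection{General horocyclic products}

We write $|y-y'|$ for the distance in the spaces $A$ and $B$ below, and $B(y,r)$ for closed balls. A complete metric space $A$ is \emph{Ahlfors $\al$-regular}, where $\al>0$, if it has a Borel measure $\mu$ such that $r^\al/C\le\mu(B(y,r))\le Cr^\al$ for all $y\in A$ and all $r>0$. In particular, such a space is unbounded.

\begin{defi}\label{d:W}
Let $W(A)$ be the set $\R\times A\times\Z$ with the graph metric in which $(x,y,t)$ and $(x',y',t')$ are \emph{neighbours} if
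\begin{equation*}
|t-t'|\le 1,\qquad |x-x'|\le e^{\min(t,t')},\qquad |y-y'|\le e^{-\max(t,t')}.
\end{equation*}
We call $t$ the \emph{level} of $(x,y,t)$.
\end{defi}

This is a model of the horocyclic product of the hyperbolic plane with the hyperbolic cone over $A$. Cantor sets give the treebolic spaces, snowflaked lines give the Sol geometries, and a Carnot group $N$ gives a solvable Lie group $(\R\times N)\rtimes\R$.

Following G.~David and S.~Semmes \cite{DS}, we call a map $\psi\colon A\to B$ \emph{DS-regular} if it is Lipschitz and there is a constant $C$ such that, for every $r>0$, the preimage of each ball of radius $r$ can be covered by $C$ balls of radius $r$. The next theorem turns the large scale problem into one about Lipschitz maps between fractals.

\begin{theorem}\label{t:exist}
Let $A$ and $B$ be Ahlfors regular spaces of any dimensions.
\begin{enumerate}
\item There is a regular map $W(A)\to W(B)$ if and only if there is a DS-regular map $A\to B$.
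\item There is a coarse embedding $W(A)\to W(B)$ if and only if there is a bilipschitz embedding $A\to B$. In this case there is a quasi-isometric embedding as well.
\end{enumerate}
\end{theorem}

Most of our work goes into the following description of the individual maps.

\begin{theorem}\label{t:rigid}
Let $A$ be Ahlfors $\al$-regular, let $B$ be Ahlfors $\be$-regular, and assume that $\al\ge 1$ or $\be\le 1$. Then every regular map $W(A)\to W(B)$ is at bounded distance from a map of the form
\begin{equation}\label{e:product}
(x,y,t)\mapsto(\varphi(x),\psi(y),t)\qquad\text{or}\qquad (x,y,t)\mapsto(\psi(y),\varphi(x),-t),
\end{equation}
where $\varphi$ and $\psi$ are DS-regular. Here $\varphi\colon\R\to\R$, $\psi\colon A\to B$ in the first case, and $\varphi\colon\R\to B$, $\psi\colon A\to\R$ in the second.
\end{theorem}

For quasi-isometries of $\Sol_\al$ this is the rigidity theorem of \cite{EFW1,EFW2}. We do not use that theorem, but we borrow from its proof the use of boxes, of quadrilaterals, and of volume counting to rule out changes of direction. In addition we use a discrete version of the form $dx\wedge dy$, the classical tool for showing that Sol has exponential Dehn function, see \cite[Chapter~8]{E}. In our argument, area prevents the height from changing faster than at unit speed along typical vertical segments, and volume prevents it from changing more slowly. Since the two bounds match, a second application of the area estimate carries the information from typical segments to all of them.

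\subsection{Structure of the paper}
After fixing notation in Section~\ref{s:prel}, we prove the volume and area estimates in Section~\ref{s:est}. Section~\ref{s:typical} describes the height along typical vertical segments, and Theorem~\ref{t:rigid} is proved in Section~\ref{s:rigid}. Theorems~\ref{t:exist} and \ref{t:class} and Corollary~\ref{c:BS} are deduced in Section~\ref{s:boundary}. Section~\ref{s:open} lists some remaining problems.

\section{Preliminaries}\label{s:prel}

A map $f$ between metric spaces is \emph{regular} if, for some $L$, we have $d(f(v),f(w))\le Ld(v,w)+L$ for all $v,w$, and the preimage of every unit ball can be covered by $L$ unit balls. It is a \emph{coarse embedding} if it satisfies the same inequality and $d(f(v),f(w))\to\infty$ uniformly as $d(v,w)\to\infty$. In the spaces we consider, every ball of radius $R$ can be covered by $C(R)$ unit balls. Hence coarse embeddings are regular, and regularity is preserved by composition and by bounded perturbation.

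Let $v=(x,y,t)$ and $w=(x',y',t')$ be points of $W(A)$, and let $R\geq 0$ be an integer. By Definition~\ref{d:W},
\begin{equation}\label{e:ball1}
d(v,w)\le R\ \Longrightarrow\ |t-t'|\le R,\quad |x-x'|\le Re^{t+R},\quad |y-y'|\le Re^{-t+R}.
\end{equation}
By changing $x$ at level $t+R$ and $y$ at level $t-R$ we also see that
\begin{equation}\label{e:ball2}
|t-t'|\le R,\quad |x-x'|\le e^{t+R},\quad |y-y'|\le e^{-t+R}\ \Longrightarrow\ d(v,w)\le 5R+2.
\end{equation}

A \emph{cell} is a set of the form $B(x,e^t)\times B(y,e^{-t})\times\{t\}$. In an Ahlfors $\al$-regular space a ball of radius $Kr$, where $K\ge1$, can be covered by $CK^\al$ balls of radius $r$. So every unit ball of $W(A)$ is covered by boundedly many cells, and every cell lies in a unit ball. We may therefore use cells instead of unit balls in the definition of a regular map.

\begin{lemma}\label{l:product}
Let $F$ be a map of one of the forms \eqref{e:product}. Then $F$ is regular if and only if $\varphi$ and $\psi$ are DS-regular. If $F$ is a coarse embedding, then $\varphi$ and $\psi$ are bilipschitz embeddings. If they are bilipschitz embeddings, then $F$ is a quasi-isometric embedding.
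\end{lemma}

\begin{proof}
By \eqref{e:ball1} and \eqref{e:ball2}, the images of neighbours are at bounded distance if and only if $\varphi$ and $\psi$ are Lipschitz. The preimage of a cell lies at a single level $t$, and it is the product of the $\varphi$-preimage of a ball of radius $e^t$ and the $\psi$-preimage of a ball of radius $e^{-t}$. This gives the first statement.

Let $F$ be a coarse embedding and suppose that $|\psi(y)-\psi(y')|\le e^{-t}$. Then the images of $(0,y,t)$ and $(0,y',t)$ are neighbours, so these points are at bounded distance, and $|y-y'|\le Ce^{-t}$ by \eqref{e:ball1}. Hence $\psi$ is bilipschitz, and the same argument applies to $\varphi$. For the last statement apply \eqref{e:ball1} in $W(B)$ and then \eqref{e:ball2} in $W(A)$.
\end{proof}

Let $\Q_n$ be the set of sequences $(\xi_i)_{i\in\Z}$ with terms in $\{0,\dots,n-1\}$ that vanish for all sufficiently negative $i$. The distance of two sequences is $n^{-i}$, where $i$ is the first index at which they differ. Let $\Q_{n,\al}$ (for $\al>0$) and $\R_\al$ (for $\al\ge1$) be $\Q_n$ and $\R$ with their metrics raised to the power $1/\al$. These spaces are Ahlfors $\al$-regular, and $\Q_{n,\al}$ is ultrametric.

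The inclusion $W(\R_\al)\to\Sol_\al$ is a quasi-isometry. So is the map $W(\Q_{n,\al})\to\HT_{n,\al}$ sending $(x,y,t)$ to the point $x+ie^t$ of the hyperbolic plane that belongs to the end $y$ of the tree. Indeed, both maps have coarsely dense image, they send neighbours to points at bounded distance, and by \eqref{e:ball2} points with images at bounded distance are at bounded distance.

\section{Volume and area estimates}\label{s:est}

In Sections~\ref{s:est}--\ref{s:rigid} we fix $A$ and $B$ as in Theorem~\ref{t:rigid} and a regular map
\begin{equation*}
f=(X,Y,H)\colon W(A)\to W(B).
\end{equation*}
The letter $C$ denotes constants depending only on $A$, $B$ and $f$. Each level can be divided into countably many Borel sets, each contained in a cell. After a bounded perturbation $f$ is constant on these sets, so we may assume that $f$ is Borel. By \eqref{e:ball1} there is an $L$ such that for any neighbours $v,w$ we have
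\begin{equation}\label{e:step}
\begin{gathered}
|H(v)-H(w)|\le L,\\
|X(v)-X(w)|\le Ce^{H(v)},\qquad |Y(v)-Y(w)|\le Ce^{-H(v)}.
\end{gathered}
\end{equation}

\begin{lemma}\label{l:volume}
Let $h,X_0\in\R$, $Y_0\in B$, $E\ge0$ and $K,K'\ge1$. The set of points of $W(A)$ at which
\begin{equation*}
|H-h|\le E,\qquad |X-X_0|\le Ke^h,\qquad |Y-Y_0|\le K'e^{-h}
\end{equation*}
can be covered by $Ce^{(2+\be)E}K(K')^\be$ cells.
\end{lemma}

\begin{proof}
The corresponding subset of $W(B)$ meets at most $2E+1$ levels, and at each of them it is covered by $C(Ke^E)(K'e^E)^\be$ cells. Now use that $f$ is regular.
\end{proof}

\begin{defi}
A \emph{box} $Q$ is given by a centre $(x_0,y_0)\in\R\times A$ and two integer levels $t_0<t_1$. Its \emph{height} is $T=t_1-t_0$. We put
\begin{equation*}
I=B(x_0,e^{t_1}/2),\qquad J=B(y_0,e^{-t_0}/2),
\end{equation*}
and for $x\in I$, $y\in J$ we put $p(x)=(x,y_0,t_0)$ and $q(y)=(x_0,y,t_1)$. The \emph{paths of $Q$} are
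\begin{equation*}
\gamma(x,y)=\bigl(p(x),\,(x,y,t_0),\,(x,y,t_0+1),\dots,(x,y,t_1),\,q(y)\bigr).
\end{equation*}
We identify $\gamma(x,y)$ with $(x,y)$. Let $\PP_I$ and $\PP_J$ be the normalized restrictions of Lebesgue measure to $I$ and of $\mu$ to $J$, and let $\PP=\PP_I\times\PP_J$.
\end{defi}

The union of the paths of $Q$ has diameter at most $CT$. The projections of a cell of level $t$ to $\R$ and to $A$ have $\PP_I$- and $\PP_J$-measure at most
\begin{equation}\label{e:cell}
Ce^{-(t_1-t)}\qquad\text{and}\qquad Ce^{-\al(t-t_0)},
\end{equation}
respectively.

\begin{lemma}\label{l:area}
Let $Q$ be a box and let $t_0\le r\le s\le t_1$ be integers. Let $x,x'\in I$ and $y,y'\in J$ satisfy $|x-x'|\le e^s$ and $|y-y'|\le e^{-r}$. Suppose that $H(v)\le H(w)+E$ whenever $v$ precedes $w$ on one of the paths $\gamma(x,y)$, $\gamma(x',y)$, $\gamma(x,y')$, $\gamma(x',y')$, where $E\ge0$. Then
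\begin{equation*}
|X(p(x))-X(p(x'))|\cdot|Y(q(y))-Y(q(y'))|\le Ce^{s-r}+CT^2e^E.
\end{equation*}
If the assumption holds for $-H$ instead of $H$, then the same inequality holds with $X$ and $Y$ interchanged.
\end{lemma}

\begin{proof}
Fix $Y_0\in B$ and let $u(v)=|Y(v)-Y_0|$. For neighbours $v,w$ define
\begin{equation*}
\omega(v,w)=\tfrac12\bigl(X(v)+X(w)\bigr)\bigl(u(w)-u(v)\bigr).
\end{equation*}
This is antisymmetric, and we extend it additively to paths. On a closed path its value does not change if a constant is subtracted from $X$. Hence \eqref{e:step} gives $|\omega|\le C$ on every closed path of length at most $7$. We call such paths \emph{short}.

We claim that the cycle
\begin{equation*}
\Gamma=\gamma(x,y)-\gamma(x',y)+\gamma(x',y')-\gamma(x,y')
\end{equation*}
is a sum of at most $C(e^{s-r}+T)$ short closed paths. Using four triangles, we first replace the detours through $p(x)$, $p(x')$, $q(y)$, $q(y')$ by single edges. For $r\le k\le t_1$ let $n_k$ be the least element of $\{1,2,4,\dots\}$ with $n_k\ge e^{s-k}$. Dividing $[x,x']$ into $n_k$ equal parts gives a path from $(x,y,k)$ to $(x',y,k)$ at level $k$. As $n_k/n_{k+1}\in\{1,2,4\}$, the strip between the paths at levels $k$ and $k+1$ splits into $n_{k+1}$ short closed paths. We do the same for $y'$. The two paths at level $r$ are joined by a ladder of $n_r$ squares, because $|y-y'|\le e^{-r}$. For the same reason, below level $r$ the vertical segments over $(x,y)$ and $(x,y')$ are joined by a ladder of $r-t_0$ squares, and likewise for $x'$. These closed paths add up to $\Gamma$, which proves the claim. Consequently
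\begin{equation}\label{e:stokes}
|\omega(\Gamma)|\le C(e^{s-r}+T).
\end{equation}

If $v$ is a vertex of $\gamma(x,y)$, then our assumption and \eqref{e:step} give $|X(v)-X(p(x))|\le CTe^{H(v)+E}$, while $u$ changes by at most $Ce^{-H(v)}$ along an edge at $v$. Thus
\begin{equation*}
\omega(\gamma(x,y))=X(p(x))\bigl(u(q(y))-u(p(x))\bigr)+O(T^2e^E),
\end{equation*}
and similarly for the other three paths. Summing, we obtain
\begin{equation*}
\omega(\Gamma)=\bigl(X(p(x))-X(p(x'))\bigr)\bigl(u(q(y))-u(q(y'))\bigr)+O(T^2e^E).
\end{equation*}
Taking $Y_0=Y(q(y'))$ and using \eqref{e:stokes} proves the first statement. For the second we traverse the paths backwards, which gives
\begin{equation*}
\omega(\Gamma)=\bigl(X(q(y))-X(q(y'))\bigr)\bigl(u(p(x'))-u(p(x))\bigr)+O(T^2e^E),
\end{equation*}
and we take $Y_0=Y(p(x))$.
\end{proof}

From now on we often consider sequences of boxes with $T\to\infty$. We suppress the index of the sequence, and all $o(\cdot)$ terms are uniform in the remaining variables. The next lemma bounds the two factors in Lemma~\ref{l:area} from below.

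\begin{lemma}\label{l:spread}
Fix $\lambda>0$ and $0<\theta<1$. Consider a sequence of boxes with $T\to\infty$, of numbers $c$ and of Borel sets $G\subset I\times J$, such that $H=\lambda t+c+o(T)$ along the paths in $G$. Then, uniformly in $y$ and $X_0$,
\begin{equation*}
\PP_I\bigl\{x:(x,y)\in G,\ |X(p(x))-X_0|\le e^{c+\lambda(t_1-\theta T)}\bigr\}\le e^{-\theta T+o(T)},
\end{equation*}
and uniformly in $x$ and $Y_0$,
\begin{equation*}
\PP_J\bigl\{y:(x,y)\in G,\ |Y(q(y))-Y_0|\le e^{-c-\lambda(t_0+\theta T)}\bigr\}\le e^{-\al\theta T+o(T)}.
\end{equation*}
\end{lemma}

\begin{proof}
Let $t=\lfloor t_1-\theta T\rfloor$ and $h=\lambda t+c$, and let $x$ belong to the first set. Summing \eqref{e:step} along $\gamma(x,y)$, below level $t$ for $X$ and above level $t$ for $Y$, we find that at the point $(x,y,t)$
\begin{equation*}
H=h+o(T),\qquad |X-X_0|\le e^{h+o(T)},\qquad |Y-Y(q(y))|\le e^{-h+o(T)}.
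\end{equation*}
By Lemma~\ref{l:volume} these points lie in $e^{o(T)}$ cells, so \eqref{e:cell} gives the first bound. The second follows in the same way at level $\lfloor t_0+\theta T\rfloor$, where $X$ is compared with $X(p(x))$ and $Y$ with $Y_0$.
\end{proof}

By the \emph{flip} we mean replacing $(X,Y,H)$ by $(Y,X,-H)$. It preserves \eqref{e:step} and Lemma~\ref{l:area}, and in Lemma~\ref{l:volume} it only exchanges the exponents of $K$ and $K'$. Hence Lemma~\ref{l:spread} also holds after the flip.

\section{The height along typical paths}\label{s:typical}

Here we show that $H$ is close to $\pm t+c$ along all but an exponentially small proportion of the paths of a box. The \emph{profile} of $\gamma(x,y)$ is the function on $[0,1]$ obtained by linear interpolation from
\begin{equation*}
k/T\mapsto \bigl(H(x,y,t_0+k)-H(x,y,t_0)\bigr)/T\qquad(k=0,\dots,T).
\end{equation*}
Profiles are $L$-Lipschitz and vanish at $0$, so they lie in a compact subset of $C[0,1]$.

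\begin{lemma}\label{l:profile}
Consider a sequence of boxes with $T\to\infty$ and of Borel sets $G\subset I\times J$ with $\PP(G)\ge e^{-o(T)}$. Suppose that the profiles of all paths in $G$ are within $o(1)$ of a fixed function $g$. Then $g(s)\equiv s$ or $g(s)\equiv -s$.
\end{lemma}

\begin{proof}
As $H$ takes $O(T)$ values in a box, by passing to a subset of $G$ we may assume that $H(x,y,t_0)$ has the same value $h_0$ for all $(x,y)\in G$.

First we show that $g$ is $1$-Lipschitz. Otherwise $\lambda=|g'(s_0)|>1$ at some point $s_0\in(0,1)$ of differentiability. Let $\tau\to0$ so slowly that $\tau T\to\infty$, that $\log\PP(G)=o(\tau T)$, and that the profiles are within $o(\tau)$ of $g$. Consider the boxes with levels $t_0+\lfloor s_0T\rfloor$ and $t_0+\lfloor(s_0+\tau)T\rfloor$. We can cover $I\times J$ by sets $I'\times J'$ belonging to such boxes, with total measure at most $C$ times the measure of $I\times J$. In one of them $G$ has relative measure at least $\PP(G)/C$. Passing to these smaller boxes, and applying the flip if $g'(s_0)<0$, we obtain a new sequence in which $\PP(G)\ge e^{-o(T)}$ and $H=\lambda t+c+o(T)$ along the paths in $G$.

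Fix $\theta>0$ with $\lambda(1-2\theta)>1$, and choose $x,x'\in I$ and $y,y'\in J$ independently at random. By two applications of the Cauchy--Schwarz inequality, all four paths determined by them are in $G$ with probability at least $\PP(G)^4\ge e^{-o(T)}$. The probabilities in Lemma~\ref{l:spread} are exponentially small, so for one of these quadruples
\begin{equation*}
|X(p(x))-X(p(x'))|\cdot|Y(q(y))-Y(q(y'))|\ge e^{\lambda(1-2\theta)T}.
\end{equation*}
By Lemma~\ref{l:area} the left hand side is at most $Ce^T+e^{o(T)}$, a contradiction.

We return to the original sequence and the original $(X,Y,H)$. Let $g_-=\min g$ and $g_+=\max g$. By the Cauchy--Schwarz inequality there is a $y_1\in J$ such that
\begin{equation*}
G'=\{(x,y)\in G:(x,y_1)\in G\}
\end{equation*}
has probability at least $\PP(G)^2$. Fix $s\in[0,1]$ and let $t=t_0+\lfloor sT\rfloor$. If $(x,y)\in G'$, then $(x,y,t)$ is joined to $q(y_1)$ through $p(x)$ by a path of length at most $2T+4$ along which
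\begin{equation*}
g_-T-o(T)\le H-h_0\le g_+T+o(T).
\end{equation*}
Hence at $(x,y,t)$ we have $H=h_0+g(s)T+o(T)$ and
\begin{equation*}
|X-X(q(y_1))|\le e^{h_0+g_+T+o(T)},\qquad |Y-Y(q(y_1))|\le e^{-h_0-g_-T+o(T)}.
\end{equation*}
By Lemma~\ref{l:volume} these points lie in $\exp\bigl((g_+-g(s))T+\be(g(s)-g_-)T+o(T)\bigr)$ cells. By \eqref{e:cell} each cell accounts for probability at most $Ce^{-(1-s)T-\al sT}$. Since $\PP(G')\ge e^{-o(T)}$, we conclude that
\begin{equation*}
1-s+\al s\le g_+-g(s)+\be\,(g(s)-g_-).
\end{equation*}
If $\al\ge1$, take $s$ with $g(s)=g_-$. If $\be\le1$, take $s=0$. In both cases we get $g_+-g_-\ge1$. As $g$ is $1$-Lipschitz on $[0,1]$ and $g(0)=0$, the lemma follows.
\end{proof}

\begin{prop}\label{p:typical}
To every box $Q$ one can assign a sign $\sigma(Q)\in\{1,-1\}$ and a number $c(Q)$ with the following property. Call a path of $Q$ \emph{$\eps$-good} if
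\begin{equation*}
|H-\sigma(Q)t-c(Q)|\le\eps T
\end{equation*}
at all of its vertices. For every $\eps>0$ there is a $\kappa>0$ such that, in every sufficiently high box, the paths that are not $\eps$-good have probability at most $e^{-\kappa T}$.
\end{prop}

\begin{proof}
Fix a small $\eps>0$. We call an event \emph{rare} if for some $\kappa>0$ its probability is at most $e^{-\kappa T}$ in all sufficiently high boxes. We call a path \emph{straight with sign $\sigma$} if the oscillation of $H-\sigma t$ along it is at most $\eps T$.

It is rare that a path is straight with neither sign. Otherwise there is a sequence of boxes with $T\to\infty$ in which such paths have probability at least $e^{-o(T)}$. By compactness, we can cover the set of all profiles by $e^{o(T)}$ balls of radius $o(1)$. Choosing the most likely ball and passing to a subsequence, we get sets $G$ of non-straight paths that satisfy the assumptions of Lemma~\ref{l:profile}. This contradicts the conclusion of that lemma.

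Next, it is rare that $\gamma(x,y)$ is straight with sign $1$ and $\gamma(x',y)$ is straight with sign $-1$, where $x,x',y$ are independent. To see this, fix $x,x'$ and let $h=H(p(x))+T$. For every such $y$ we have $|H(q(y))-h|\le\eps T$. Moreover, $H\le h+\eps T$ along $\gamma(x,y)$ and $H\ge h-2\eps T$ along $\gamma(x',y)$. So \eqref{e:step} gives
\begin{equation*}
|X(q(y))-X(p(x))|\le CTe^{h+\eps T},\qquad |Y(q(y))-Y(p(x'))|\le CTe^{-h+2\eps T}.
\end{equation*}
By Lemma~\ref{l:volume} and \eqref{e:cell}, these $y$ have probability at most $CT^{1+\be}e^{(C\eps-\al)T}$, which is exponentially small if $\eps$ is small.

Similarly, it is rare that $\gamma(x,y)$ has sign $1$ and $\gamma(x,y')$ has sign $-1$. Here we fix $y,y'$ and let $h=H(q(y))-T$. Then $|H(p(x))-h|\le\eps T$ and
\begin{equation*}
|X(p(x))-X(q(y'))|\le CTe^{h+2\eps T},\qquad |Y(p(x))-Y(q(y))|\le CTe^{-h+\eps T},
\end{equation*}
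so these $x$ have probability at most $CT^{1+\be}e^{(C\eps-1)T}$.

Thus, outside a rare event, the paths $\gamma(x,y)$, $\gamma(x',y)$ and $\gamma(x',y')$ are straight with the same sign $\sigma$. Consecutive ones share a vertex, so $H-\sigma t$ has oscillation at most $3\eps T$ on their union. Fixing $(x',y')$ by Fubini's theorem, we obtain a sign $\sigma_\eps$ and a number $c_\eps$ such that $|H-\sigma_\eps t-c_\eps|\le3\eps T$ along all paths outside a rare set.

It remains to remove the dependence on $\eps$. Consider the triples $(\sigma,c,E)$ such that $|H-\sigma t-c|\le E$ along a set of paths of probability at least $1/2$. Take $\sigma(Q)$ and $c(Q)$ from a triple whose $E$ is within $1$ of the infimum. In high boxes $E\le3\eps T+1$, and some path satisfies both estimates. So $\sigma(Q)t+c(Q)$ and $\sigma_\eps t+c_\eps$ differ by at most $6\eps T+1$ on $[t_0,t_1]$. Therefore it is rare that a path is not $10\eps$-good.
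\end{proof}

\section{Rigidity, proof of Theorem~\ref{t:rigid}}\label{s:rigid}

A given vertical line may be atypical in every box that contains it. To control it, we compare the numbers $c(Q)$ for the boxes centred on the line. It is essential that $\eta$ in the next lemma is fixed while the error is $o(T)$.

\begin{lemma}\label{l:stable}
There is an $\eta\in(0,1/10)$ with the following property. Let $Q$ be a box with levels $t_0,t_1$ and height $T$. Let $Q'$ be the box with the same centre and with levels $t_0+i$, $t_1-j$, where $0\le i,j\le\eta T$. Then $\sigma(Q')=\sigma(Q)$ if $T$ is large, and $c(Q')=c(Q)+o(T)$ uniformly as $T\to\infty$.
\end{lemma}

\begin{proof}
Let $\kappa$ be given by Proposition~\ref{p:typical} for $\eps=1/10$, and choose $\eta<1/10$ with $(1+\al)\eta<\kappa$. It is enough to consider a sequence of pairs $Q,Q'$ with $T\to\infty$. We mark the objects belonging to $Q'$ by a prime, and we call an event \emph{likely} if its probability tends to $1$.

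We have $\PP(I'\times J')\ge e^{-(1+\al)\eta T}/C$. Hence
\begin{equation}\label{e:likely}
\begin{gathered}
\text{a random element of $I'\times J'$, of $I'\times J$ or of $I\times J'$}\\
\text{is likely to be a $\tfrac1{10}$-good path of $Q$.}
\end{gathered}
\end{equation}
By Proposition~\ref{p:typical}, if $\eps\to0$ slowly enough, then a random path of $Q$ is likely to be $\eps$-good, and so is a random path of $Q'$. In particular, some $(x,y)\in I'\times J'$ is $\frac1{10}$-good in $Q$ and $o(1)$-good in $Q'$. As $Q'$ has height at least $4T/5$, this implies
\begin{equation}\label{e:rough}
\sigma'=\sigma\qquad\text{and}\qquad |c'-c|\le T/10+o(T).
\end{equation}
Applying the flip if necessary, we may assume that $\sigma=1$. Fix $0<\theta<1/10$. Lemma~\ref{l:spread} applies with $\lambda=1$ to the $o(1)$-good paths of either box.

Choose $x_1,x_2\in I'$ and $y_1,y_2\in J$ independently at random. It is likely that
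\begin{align*}
|X(p'(x_1))-X(p'(x_2))|&\ge e^{c'+t_1-j-\theta T},\\
|Y(q(y_1))-Y(q(y_2))|&\ge e^{-c-t_0-\theta T}.
\end{align*}
Indeed, for an independent random $y\in J'$ the path $(x_1,y)$ of $Q'$ is likely to be $o(1)$-good, so the first inequality follows from Lemma~\ref{l:spread} in $Q'$. The second follows from the same lemma in $Q$, using an independent random $x\in I$. By \eqref{e:likely} the paths $(x_1,y)$ and $(x_2,y)$ are also likely to be $\frac1{10}$-good in $Q$. Summing \eqref{e:step} along them and using \eqref{e:rough}, we get for $k=1,2$ that
\begin{equation*}
|X(p(x_k))-X(p'(x_k))|\le CTe^{c+t_0+i+T/10}\le e^{c'+t_0+3T/10+o(T)}.
\end{equation*}
This is negligible compared with the first lower bound. Finally, by \eqref{e:likely} the four paths $(x_k,y_l)$ are likely to be $\frac1{10}$-good in $Q$. Then Lemma~\ref{l:area} applies with $r=t_0$, $s=t_1-j$ and $E=T/5$, and it gives
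\begin{equation*}
\tfrac12e^{c'-c+T-j-2\theta T}\le Ce^{T-j}+CT^2e^{T/5}\le Ce^{T-j}.
\end{equation*}
Hence $c'-c\le2\theta T+C$ for large $T$.

Now choose $x_1,x_2\in I$ and $y_1,y_2\in J'$. For the same reasons it is likely that
\begin{align*}
|X(p(x_1))-X(p(x_2))|&\ge e^{c+t_1-\theta T},\\
|Y(q'(y_1))-Y(q'(y_2))|&\ge e^{-c'-t_0-i-\theta T},\\
|Y(q(y_k))-Y(q'(y_k))|&\le CTe^{-c-t_1+j+T/10}\le e^{-c'-t_0-7T/10+o(T)},
\end{align*}
and that the four paths are $\frac1{10}$-good in $Q$. Lemma~\ref{l:area} with $r=t_0+i$ and $s=t_1$ gives $\frac12e^{c-c'+T-i-2\theta T}\le Ce^{T-i}$, so $c-c'\le2\theta T+C$. As $\theta$ can be arbitrarily small, the lemma follows.
\end{proof}

\begin{lemma}\label{l:lines}
There is a sign $\sigma$ such that for all $x\in\R$, $y\in A$ and $t\le t'$ we have
\begin{equation}\label{e:drift}
\sigma\bigl(H(x,y,t')-H(x,y,t)\bigr)\ge(t'-t)/2-C.
\end{equation}
\end{lemma}

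\begin{proof}
Fix $T$ so large that in Lemma~\ref{l:stable} the signs agree and $|c(Q')-c(Q)|\le N/4$, where $N=\lfloor\eta T\rfloor\ge1$, and that every box of height $T-N$ has a $1$-good path. For $k\in\Z$ let $Q_k$ be the box with centre $(x,y)$ and levels $kN$ and $kN+T-N$. We compare both $Q_k$ and $Q_{k+1}$ with the box with the same centre and levels $kN$ and $kN+T$. This shows that all $Q_k$ have the same sign $\sigma$, and that $|c(Q_{k+1})-c(Q_k)|\le N/2$. Since $T$ is fixed, $(x,y,kN)$ is at bounded distance from a $1$-good path of $Q_k$, so
\begin{equation*}
|H(x,y,kN)-\sigma kN-c(Q_k)|\le C.
\end{equation*}
This proves \eqref{e:drift} with a sign that may depend on $(x,y)$. But two vertical lines with the same $x$ are neighbours at all sufficiently low levels, and two with the same $y$ are neighbours at all sufficiently high levels. So the sign is constant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:rigid}]
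If $\sigma=-1$ in Lemma~\ref{l:lines}, we apply the flip. Thus \eqref{e:drift} holds with sign $1$, and $X$ and $Y$ take values in Ahlfors regular spaces of dimensions $d_1$ and $d_2$, where $(d_1,d_2)$ is $(1,\be)$ or $(\be,1)$.

By \eqref{e:step}, \eqref{e:drift} and completeness, the limits
\begin{equation*}
\varphi(x)=\lim_{t\to-\infty}X(x,y,t),\qquad \psi(y)=\lim_{t\to\infty}Y(x,y,t)
\end{equation*}
exist. The first does not depend on $y$ and the second does not depend on $x$, because the relevant lines are eventually neighbours. Summing geometric series, at every point $(x,y,t)$ we get
\begin{equation}\label{e:limit}
|X-\varphi(x)|\le Ce^{H},\qquad |Y-\psi(y)|\le Ce^{-H}.
\end{equation}

We claim that
\begin{equation}\label{e:diam}
\begin{split}
H(x,y,t)&=\log\diam\varphi(B(x,e^t))+O(1)\\
&=-\log\diam\psi(B(y,e^{-t}))+O(1).
\end{split}
\end{equation}
Let $H_0=H(x,y,t)$. By \eqref{e:step} and \eqref{e:limit}, the two diameters are at most $Ce^{H_0}$ and $Ce^{-H_0}$. Suppose that the first is at most $e^{H_0-Lk}$ for some integer $k\ge1$. At the points $(x',y,t-k)$ with $|x'-x|\le e^t$ we have $|H-H_0|\le L(k+1)$, and hence $|X-\varphi(x)|\le Ce^H$ and $|Y-\psi(y)|\le Ce^{-H}$. Applying Lemma~\ref{l:volume} separately for each value of $H$, we see that these points lie in $Ck$ cells. Thus $e^t\le Cke^{t-k}$, and so $k\le C$. Likewise, if the second diameter is at most $e^{-H_0-Lk}$, then the points $(x,y',t+k)$ with $|y'-y|\le e^{-t}$ lie in $Ck$ cells. Then $e^{\al k}\le Ck$, and again $k\le C$. This proves \eqref{e:diam}.

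The first expression in \eqref{e:diam} does not involve $y$ and the second does not involve $x$. Hence $H(x,y,t)=h(t)+O(1)$ for some function $h$. Let $k\ge0$ and $\Delta=h(t+k)-h(t)$, so that $\Delta\ge-C$ by \eqref{e:drift}. An interval of length $2e^{t+k}$ is covered by a chain of $\lceil e^k\rceil$ intervals of length $2e^t$, so \eqref{e:diam} gives $\Delta\le k+C$.

For the opposite inequality, use \eqref{e:limit}, \eqref{e:diam} and Lemma~\ref{l:volume}. They show that $B(x,e^{t+k})\times\{y\}\times\{t\}$ is covered by $Ce^{d_1\Delta}$ cells and that $\{x\}\times B(y,e^{-t})\times\{t+k\}$ is covered by $Ce^{d_2\Delta}$ cells. Therefore
\begin{equation*}
k\le d_1\Delta+C\qquad\text{and}\qquad \al k\le d_2\Delta+C.
\end{equation*}
If $d_1\le1$, the first inequality gives $\Delta\ge k-C$. Otherwise $d_1=\be>1$, so $d_2=1$ and $\al\ge1$, and the second inequality gives the same.

We have shown that $H=t+O(1)$. By \eqref{e:limit} and \eqref{e:ball2}, after undoing the flip if it was applied, $f$ is at bounded distance from a map of the form \eqref{e:product}. By Lemma~\ref{l:product}, $\varphi$ and $\psi$ are DS-regular.
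\end{proof}

\section{Maps between Cantor sets and lines}\label{s:boundary}

It remains to decide when DS-regular maps exist. The first lemma goes back to P.~Mattila and P.~Saaranen \cite{MS}, see also \cite{DWXX}. We include the short argument.

\begin{lemma}\label{l:embed}
Let $A$ be Ahlfors $\al$-regular and let $B$ be Ahlfors $\be$-regular, where $\al<\be$. If $A$ is ultrametric or $\al<1$, then there is a bilipschitz embedding $A\to B$.
\end{lemma}

\begin{proof}
Let $\al<1$. A chain with steps at most $\eps r$ joining two points at distance $r$ contains at least $1/(3\eps)-1$ points that are $\eps r$-separated and lie in a ball of radius $r$. There can be only $C\eps^{-\al}$ such points, so $\eps$ is bounded from below. Hence the infimum of the longest step, over all chains from $y$ to $y'$, is an ultrametric comparable to $|y-y'|$. So we may assume that $A$ is ultrametric.

Let $R\ge2$ be large and let $\mathcal D_k$, $k\in\Z$, be the partition of $A$ into balls of radius $R^{-k}$. Each $D\in\mathcal D_k$ has at most $CR^\al$ children in $\mathcal D_{k+1}$. Each ball $B(z,R^{-k}/2)\subset B$ contains a $4R^{-k-1}$-separated set that includes $z$ and has at least $R^\be/C\ge CR^\al$ points. Fix $y_0\in A$ and $z_0\in B$, and put $z(D)=z_0$ whenever $y_0\in D$. Every other $D$ descends from one of these. So we can define $z(\cdot)$ recursively by giving the children of $D\in\mathcal D_k$ distinct points of the separated set in $B(z(D),R^{-k}/2)$. Let $\psi(y)$ be the limit of $z(D)$ as $D$ shrinks to $y$. Then $|\psi(y)-z(D)|\le R^{-k}$ for $y\in D\in\mathcal D_k$. Hence $R^{-k-1}<|y-y'|\le R^{-k}$ implies $2R^{-k-1}\le|\psi(y)-\psi(y')|\le2R^{-k}$.
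\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:exist}]
The conditions are sufficient by Lemma~\ref{l:product}, applied with $\varphi$ the identity. If $\al<1<\be$, then both conditions hold by Lemma~\ref{l:embed}, since a bilipschitz embedding is DS-regular. Otherwise Theorem~\ref{t:rigid} applies to any regular map $f\colon W(A)\to W(B)$, and either $\psi$ or $\varphi\circ\psi$ is a DS-regular map $A\to B$. If $f$ is a coarse embedding, then this map is a bilipschitz embedding by Lemma~\ref{l:product}.
\end{proof}

When the dimensions are equal, there is an arithmetic obstruction. For bilipschitz homeomorphisms it is due to K.~J.~Falconer and D.~T.~Marsh \cite{FaM} and to D.~Cooper \cite[Appendix]{FM}. For Lipschitz surjections it is due to R.~Balka and T.~Keleti \cite{BK}, see also \cite{G}. As in \cite{BK}, we exploit that a covering number is an integer, and we combine this with the density argument of \cite{FaM,FM}.

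\begin{lemma}\label{l:power}
If there is a DS-regular map $\psi\colon\Q_m\to\Q_n$, then $m$ and $n$ have a common power.
\end{lemma}

\begin{proof}
Let $\mu_m$ be the measure on $\Q_m$ giving mass $m^{-i}$ to each ball of radius $m^{-i}$, and define $\mu_n$ likewise. By DS-regularity, the non-zero measure $\nu=\psi_*\mu_m$ satisfies $\nu\le C\mu_n$. So there is a point $z$ at which $\rho_j=n^j\nu(B(z,n^{-j}))$ tends to a positive finite limit as $j\to\infty$.

Let $\psi$ be $K$-Lipschitz and let $i(j)$ be the least integer with $Km^{-i(j)}\le n^{-j}$. As the spaces are ultrametric, $\psi^{-1}(B(z,n^{-j}))$ is a disjoint union of balls of radius $m^{-i(j)}$. If $N_j$ is their number, then
\begin{equation*}
\rho_j=N_jm^{-i(j)}n^j.
\end{equation*}
The integers $N_j$ and $i(j+1)-i(j)$ are bounded, so $\rho_{j+1}/\rho_j$ takes finitely many values. This ratio tends to $1$, so $\rho_j$ is eventually constant. Choosing large $j<j'$ with $N_j=N_{j'}$, we obtain $m^{i(j')-i(j)}=n^{j'-j}$.
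\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:class}]
By Theorem~\ref{t:exist} we have to study DS-regular maps and bilipschitz embeddings $\psi\colon A\to B$, where $A$ is $\Q_{m,\al}$ or $\R_\al$, and $B$ is $\Q_{n,\be}$ or $\R_\be$. If $\psi$ is DS-regular, then for $r<1$ a unit ball of $A$ can be covered by $Cr^{-\be}$ balls of radius $r$. So $\al\le\be$ is necessary.

Let $A=\R_\al$. A continuous map from $A$ to $\Q_{n,\be}$ is constant. A Lipschitz map from $A$ to $\R_\be$ is H\"older with exponent $\be/\al$ in the Euclidean metrics, so it is constant if $\be>\al$. Constant maps are not DS-regular, which proves \eqref{i:SS} and \eqref{i:ST}.

Let $A=\Q_{m,\al}$. If $\al<\be$, then Lemma~\ref{l:embed} gives a bilipschitz embedding. So let $\al=\be$. Raising both metrics to the power $\al$, we may assume that $\al=1$. If $B=\Q_n$, then a common power is necessary by Lemma~\ref{l:power}. It is also sufficient, since grouping digits shows that $\Q_m$ and $\Q_{m^i}$ are bilipschitz equivalent. This proves \eqref{i:TT}.

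Finally let $B=\R$. The map $(\xi_i)\mapsto\sum_i\xi_im^{-i}$ sends the balls of radius $m^{-k}$ onto non-overlapping intervals of length $m^{1-k}$, so it is DS-regular. This proves \eqref{i:TS}. Suppose that $\psi\colon\Q_m\to\R$ is a bilipschitz embedding. Then $\psi_*\mu_m$ is at most a constant times Lebesgue measure, so the image has a density point. Near this point, for every $\eps>0$, there are two points of the image at some distance $r>0$ that are joined by a chain in the image with steps at most $\eps r$. As $\Q_m$ is ultrametric, this gives $r\le C\eps r$, which is false for small $\eps$. So in this case there is no coarse embedding.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:BS}]
The group $\BS(1,-k)$ contains $\BS(1,k^2)$ with index $2$, so for $|p|=|p'|=1$ the statement follows from Theorem~\ref{t:class}~\eqref{i:TT}. Whyte \cite{Wh} proved that all groups $\BS(p,q)$ with $2\le|p|<|q|$ are quasi-isometric to each other. In $\BS(2,2k)$ the elements $a^2$ and $b$ generate a copy of $\BS(1,k)$. Hence each of these groups receives a coarse embedding from each of the others, and from $\BS(1,\pm k)$ for every $k\ge2$. This settles the case $|p'|\ge2$. If $|p|\ge2$ and $|p'|=1$, then a regular map $\BS(p,q)\to\BS(p',q')$ would force $|q'|$ to have a common power with both $2$ and $3$, which is impossible.
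\end{proof}

\begin{remark}\label{r:sharp}
The assumption on $\al$ and $\be$ cannot be dropped from Theorem~\ref{t:rigid}. Let $\be>1$ and $\al\be<1$. By Lemma~\ref{l:embed} there is a bilipschitz embedding $\psi\colon\Q_{2,\al\be}\to\R$. Then $(x,y,t)\mapsto(\psi(y),x,\lfloor-t/\be\rfloor)$ is a quasi-isometric embedding $W(\Q_{2,\al})\to W(\R_\be)$ whose height is not $\pm t+O(1)$.
\end{remark}

\section{Open questions}\label{s:open}

If $\al<1<\be$, then regular maps $W(A)\to W(B)$ always exist, but we have no description of them. In view of Remark~\ref{r:sharp}, one may ask whether their height is always at bounded distance from a function of $t$.

Lemma~\ref{l:area} uses that one of the two factors is the hyperbolic plane. We do not know how to classify regular maps between general horocyclic products of Heintze groups, or between the groups $\Z^d\rtimes\Z$ defined by hyperbolic matrices. In particular, if two such groups admit regular maps into each other, must they be quasi-isometric? By Theorem~\ref{t:class}, the corresponding statement is true for treebolic spaces and Sol geometries.

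\begin{thebibliography}{99}

\bibitem{BK} R.~Balka, T.~Keleti, Lipschitz images and dimensions, \emph{Adv. Math.} \textbf{446} (2024), 109669.

\bibitem{BST} I.~Benjamini, O.~Schramm, \'A.~Tim\'ar, On the separation profile of infinite graphs, \emph{Groups Geom. Dyn.} \textbf{6} (2012), 639--658.

\bibitem{DS} G.~David, S.~Semmes, \emph{Fractured fractals and broken dreams}, Oxford University Press, 1997.

\bibitem{DWXX} J.~Deng, Z.-Y.~Wen, Y.~Xiong, L.-F.~Xi, Bilipschitz embedding of self-similar sets, \emph{J. Anal. Math.} \textbf{114} (2011), 63--97.

\bibitem{E} D.~B.~A.~Epstein, J.~W.~Cannon, D.~F.~Holt, S.~V.~F.~Levy, M.~S.~Paterson, W.~P.~Thurston, \emph{Word processing in groups}, Jones and Bartlett, 1992.

\bibitem{EFW1} A.~Eskin, D.~Fisher, K.~Whyte, Coarse differentiation of quasi-isometries I: Spaces not quasi-isometric to Cayley graphs, \emph{Ann. of Math.} \textbf{176} (2012), 221--260.

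\bibitem{EFW2} A.~Eskin, D.~Fisher, K.~Whyte, Coarse differentiation of quasi-isometries II: Rigidity for Sol and lamplighter groups, \emph{Ann. of Math.} \textbf{177} (2013), 869--910.

\bibitem{FaM} K.~J.~Falconer, D.~T.~Marsh, On the Lipschitz equivalence of Cantor sets, \emph{Mathematika} \textbf{39} (1992), 223--233.

\bibitem{FM} B.~Farb, L.~Mosher, A rigidity theorem for the solvable Baumslag--Solitar groups, with an appendix by D.~Cooper, \emph{Invent. Math.} \textbf{131} (1998), 419--451.

\bibitem{G} A.~G\'asp\'ar, Lipschitz surjections between self-similar sets, arXiv:2608.16471.

\bibitem{HMT} D.~Hume, J.~M.~Mackay, R.~Tessera, Poincar\'e profiles of Lie groups and a coarse geometric dichotomy, \emph{Geom. Funct. Anal.} \textbf{32} (2022), 1063--1133.

\bibitem{J} Y.~Jiang, Translation-like actions yield regular maps, arXiv:1703.09253.

\bibitem{MS} P.~Mattila, P.~Saaranen, Ahlfors--David regular sets and bilipschitz maps, \emph{Ann. Acad. Sci. Fenn. Math.} \textbf{34} (2009), 487--502.

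\bibitem{N} P.~S.~Nairne, Embeddings of trees, Cantor sets and solvable Baumslag--Solitar groups, arXiv:2204.03983.

\bibitem{Wh} K.~Whyte, The large scale geometry of the higher Baumslag--Solitar groups, \emph{Geom. Funct. Anal.} \textbf{11} (2001), 1327--1343.

\bibitem{Wo} W.~Woess, What is a horocyclic product, and how is it related to lamplighters?, \emph{Internat. Math. Nachrichten} \textbf{224} (2013), 1--27.

\end{thebibliography}

\end{document}
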